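\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cW{\mathcal{W}}
\def\cD{\mathcal{D}}
\def\wt{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}

\title[Coarse non-amenability and optimal compression]{Coarse non-amenability, finite presentations and optimal compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented a-T-menable group without property A whose Hilbert compression is $1/2$, the largest value possible for a group without property A.
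\end{abstract}

\maketitle

\section{Introduction}

Our goal is the following result.

\begin{theorem}\label{thm:main}
There is a finitely presented group which is a-T-menable, has Hilbert compression exactly $1/2$, and does not have property A.
\end{theorem}

Property A is a coarse version of amenability due to Yu \cite{Yu}. It passes to subspaces and subgroups, and it implies coarse embeddability into a Hilbert space. The other two notions in the theorem strengthen coarse embeddability, one equivariantly and the other quantitatively.

\begin{definition}
A countable group is \emph{a-T-menable} if it acts metrically properly by affine isometries on a Hilbert space. Equivalently, the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity.
\end{definition}

\begin{definition}
The \emph{Hilbert compression} of a finitely generated group is the supremum of the numbers $\alpha\geqslant0$ for which there is a Lipschitz map $f$ from the group to a Hilbert space with $\|f(x)-f(y)\|\geqslant d(x,y)^\alpha$ whenever $d(x,y)$ is large.
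\end{definition}

Guentner and Kaminker \cite{GK} proved that a finitely generated group with Hilbert compression greater than $1/2$ has property A. Theorem \ref{thm:main} says that their threshold is sharp, even among finitely presented a-T-menable groups.

The first coarsely embeddable space of bounded geometry without property A was found by Arzhantseva, Guentner and \v Spakula \cite{AGS}. It is a union of $\Z/2$-homology covers of finite graphs. Ostrovskii \cite{Ost} used such covers to obtain examples that embed bi-Lipschitz into $\ell^1$. Building on work with Arzhantseva \cite{AO2}, Osajda \cite{Osa} then constructed finitely generated a-T-menable groups without property A. These groups are infinitely presented, and the theorem of \cite{Osa} gives no estimate on their compression. To our knowledge, neither a finitely presented a-T-menable group without property A, nor a group of Hilbert compression $1/2$ without property A, was known.

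The example is built in two stages. The first is a sharp quantitative form of Osajda's theorem.

\begin{theorem}\label{thm:walls}
There is a finitely generated, recursively presented group $G_0$ without property A which carries an invariant wall structure satisfying
$$\tfrac16\, d(x,y)\leqslant d_W(x,y)\leqslant d(x,y)\qquad(x,y\in G_0).$$
Here $d$ is a word metric and $d_W$ counts separating walls. In particular, $G_0$ is a-T-menable and embeds bi-Lipschitz into $\ell^1$.
\end{theorem}

The second is a version of Higman's embedding theorem \cite{Hig}.

\begin{theorem}\label{thm:higman}
Every finitely generated, recursively presented, a-T-menable group $G$ embeds in a finitely presented a-T-menable group $P$. If $G$ embeds bi-Lipschitz into $\ell^1$, then $P$ can be chosen with Hilbert compression at least $1/2$.
\end{theorem}

Mere coarse embeddability is easy to keep in a Higman embedding, because it survives amalgams \cite{DG}. A-T-menability does not survive amalgams in general, and the argument of \cite{DG} does not preserve compression.

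Here is a sketch of the argument. The group $G_0$ is a graphical small cancellation group whose relators are $\Z/2$-homology covers. Its walls are those of \cite{AO2,Osa}. The new observation is that a geodesic in a relator spends only a small fraction of its time above any small ball of the base graph. This replaces the lacunarity hypothesis of \cite{AO2}. Given $G$, we then build a finitely presented overgroup $Q$ from $G$ and one small cancellation group, using only direct products, increasing unions and extensions with amenable quotient. Thus $Q$ is a-T-menable, but we have no control over its compression. Finally, we apply Higman's rope trick, with $Q$ supplying the relations of $G$. The result $P$ is an iterated amalgam of products of $G$ and free groups, which gives the compression. The amalgamated subgroups are well placed thanks to $Q$, which gives a-T-menability.

The paper is arranged as follows. Section \ref{sec:relators} constructs $G_0$, and Section \ref{sec:walls} compares its two metrics. Section \ref{sec:fp} constructs $Q$. Section \ref{sec:amalgams} contains two general results on amalgams. The three theorems are proved in Section \ref{sec:results}. Section \ref{sec:questions} discusses consequences and what remains open.

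\section{Constructing the relators}\label{sec:relators}

\subsection{Graph coverings}
Fix $\lambda=1/96$. A path is \emph{reduced} if it has no backtracking. A subgraph is \emph{convex} if it contains every geodesic joining two of its vertices.

For each $g\geqslant3$, a smallest $3$-regular graph of girth at least $g$ is connected and has diameter at most $g$. This is an observation of Erd\H os and Sachs \cite{ES}: otherwise, delete two vertices at distance greater than $g$ and join their neighbours by a matching. Exhaustive search therefore gives a computable sequence of finite connected $3$-regular graphs $\Theta_n$, of girth $g_n$, such that
$$\diam\Theta_n\leqslant g_n\quad\text{and}\quad 1<\lfloor\lambda g_n\rfloor<\lfloor\lambda g_{n+1}\rfloor .$$

Let $\wt\Theta_n\to\Theta_n$ be the $\Z/2$-homology cover. A closed path in $\Theta_n$ lifts to a closed path exactly when it traverses every edge an even number of times. A \emph{fibre} is the preimage of an edge of $\Theta_n$. Distinct lifts of a vertex are at distance at least $g_n$. The next lemma is essentially due to Ostrovskii \cite{Ost}.

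\begin{lemma}\label{lem:odd}
A geodesic $\gamma$ in $\wt\Theta_n$ crosses at least $|\gamma|/3$ fibres an odd number of times.
\end{lemma}

\begin{proof}
Let $z$ be the set of edges of $\Theta_n$ traversed an odd number of times by the projection of $\gamma$, and let $x,y$ be the endpoints of that projection. Then $z$ is an edge-disjoint union of a path from $x$ to $y$ and at most $|z|/g_n$ simple cycles. For each cycle in turn, travel from $x$ to it along a geodesic, go round it, and return the same way. Then follow the path to $y$. The resulting walk has length at most $|z|+2(|z|/g_n)\diam\Theta_n\leqslant3|z|$. It traverses exactly the edges of $z$ an odd number of times, so it has a lift with the same endpoints as $\gamma$.
\end{proof}

\subsection{Small cancellation}
Osajda \cite[Theorem 2.7 and Remark 2.8]{Osa} proved that a sequence as above has a computable labelling by a finite set $S$ with two properties. The labelling is reduced, and the label of a reduced path of length at least $\lambda g_n$ in $\Theta_n$ is not the label of any other path in $\bigsqcup_m\Theta_m$. Pull this labelling back to the covers. A reduced path of length at least $\lambda g_n$ in $\wt\Theta_n$ is then determined by its label, up to a deck transformation. In particular, $\bigsqcup_n\wt\Theta_n$ satisfies the condition $Gr'(\lambda)$ of \cite{Gru}. Put
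$$G_0=\langle\, S\mid\text{labels of closed paths in the graphs }\wt\Theta_n\,\rangle .$$
This is a recursive presentation. Let $X$ be its Cayley graph.

A \emph{relator} is the image $r$ of a label-preserving map $\wt\Theta_n\to X$, and we write $g(r)=g_n$. We use three standard facts.
\begin{itemize}
\item[(R1)] Every label-preserving map $\wt\Theta_n\to X$ is an isometric embedding with convex image \cite[Lemma 2.15]{GS}.
\item[(R2)] Distinct relators $r,r'$ intersect in a convex subgraph of diameter less than $\lambda\min\{g(r),g(r')\}$.
\item[(R3)] Every cyclically reduced closed path of positive length in $X$, read cyclically, has a subpath $s$ lying on a simple cycle $c$ of some relator with $|s|>(1-3\lambda)|c|$.
\end{itemize}
Fact (R2) follows from (R1) and the uniqueness of labels. Fact (R3) is Greendlinger's lemma \cite[Section V.4]{LS}, applied to the diagrams of \cite[Lemma 2.13]{Gru}. Uniqueness of labels also shows that a relator determines its parametrization up to a deck transformation. So its fibres are well defined.

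\begin{lemma}\label{lem:chain}
Let $r_1,\dots,r_m$ be relators with $r_i\ne r_{i+1}$ and $I_i=r_i\cap r_{i+1}\neq\emptyset$ for $i<m$. Suppose that $d(I_{i-1},I_i)\geqslant g(r_i)/2$ for $1<i<m$. Then $r_i\cap r_j=\emptyset$ whenever $|i-j|\geqslant2$, and $Y=\bigcup_i r_i$ is convex.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being (R1). For disjointness we need only consider $r_1$ and $r_m$ with $m\geqslant3$. A geodesic from a vertex of $r_1\cap r_m$ to a vertex of $I_1$ would lie both in $r_1$ and in $r_2\cup\dots\cup r_m$. It would pass through $I_2$, so $I_1$ would meet $I_2$, which is impossible.

If $Y$ is not convex, there is a geodesic $\gamma$ of positive length with endpoints in $Y$ and no edge in $Y$. Let $p$ be a shortest path in $Y$ with the same endpoints. Apply (R3) to $p\gamma^{-1}$ to obtain $s\subset c\subset r$. If $r$ is one of the $r_i$, then $s$ is a subpath of $p$ and the rest of $c$ is a shortcut in $Y$. This contradicts the choice of $p$.

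So $r$ is none of the $r_i$. By (R2), it cannot meet both $I_{i-1}$ and $I_i$. A subpath of $p$ contained in $r$ therefore lies in two consecutive relators of the chain. By (R2) and the choice of $p$, it has length less than $2\lambda g(r)\leqslant2\lambda|c|$. If $s$ contains $p$, then $|s|\leqslant|p|+|\gamma|\leqslant2|p|<4\lambda|c|$. Otherwise $s$ consists of at most two subpaths of $p$ and at most one subpath of $\gamma$, and so $|s|\leqslant(4\lambda+\frac12)|c|$. Both bounds contradict (R3).
\end{proof}

\section{Walls}\label{sec:walls}

Call two edges of $X$ \emph{parallel} if they lie in the same fibre of some relator. A \emph{wall} is a class of the equivalence relation generated by parallelism. A wall meets each relator in a union of fibres, so every closed path in a relator crosses it an even number of times. By the definition of $G_0$, the same holds for every closed path in $X$.

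Hence each wall divides the vertices of $X$ into two parts. Two vertices are separated by the wall exactly when the paths joining them cross it an odd number of times. The number $d_W(x,y)$ of walls separating $x$ from $y$ is $G_0$-invariant and is at most $d(x,y)$.

Fix a geodesic $\gamma$ in $X$. For a relator $r$, the intersection $\gamma_r=\gamma\cap r$ is a subpath of $\gamma$ or is empty. Call $r$ \emph{long} if $|\gamma_r|\geqslant g(r)/2$. For such an $r$, call a fibre of $r$ \emph{bad} if one of its edges lies in the ball of radius $\lambda g(r)$ around an endpoint of $\gamma_r$. Call it \emph{good} otherwise.

\begin{lemma}\label{lem:return}
Let $e\neq e'$ be edges of $\gamma$ in the same wall. Then $e$ lies in a long relator $r$ such that the fibre of $e$ in $r$ either contains $e'$ or is bad.
\end{lemma}

\begin{proof}
Take a shortest sequence $e=e_0,e_1,\dots,e_m=e'$ in which $e_{i-1}$ and $e_i$ lie in one fibre of a relator $r_i$. By minimality, $e_{i-1}\ne e_i$ and $r_i\neq r_{i+1}$. Corresponding endpoints of $e_{i-1}$ and $e_i$ are at distance at least $g(r_i)$. If $m=1$, it follows that $r_1$ is long, and we are done.

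Let $m\geqslant2$. By (R2), we have $d(I_{i-1},I_i)\geqslant(1-2\lambda)g(r_i)$, so Lemma \ref{lem:chain} applies. The part of $\gamma$ from $e$ to $e'$ therefore lies in $\bigcup r_i$. The edge $e'$ is not in $r_1$. This follows from (R2) if $m=2$, and from disjointness if $m\geqslant3$. So $\gamma$ leaves $r_1$ at a vertex $q\in I_1$, and $q$ is an endpoint of $\gamma_{r_1}$.

Since $e_1\subset I_1$, the edge $e_1$ lies within $\lambda g(r_1)$ of $q$. Thus $e$ has an endpoint at distance at least $(1-\lambda)g(r_1)$ from $q$. So $r_1$ is long and the fibre of $e$ is bad.
\end{proof}

\begin{proposition}\label{prop:linear}
For all $x,y\in G_0$ we have $d_W(x,y)\geqslant d(x,y)/6$.
\end{proposition}

\begin{proof}
Let $\gamma$ join $x$ to $y$. Let $r$ be long, and let $e$ be an edge of $\gamma_r$ in a good fibre. Then $e$ lies in no other long relator $r'$. Indeed, by (R2) the overlap $\gamma_r\cap\gamma_{r'}$ would be shorter than both $\gamma_{r'}$ and $\lambda g(r)$. It would then contain an endpoint of $\gamma_r$ as well as $e$, making the fibre bad.

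By Lemma \ref{lem:return}, the wall of $e$ now meets $\gamma$ only in the fibre of $e$ in $r$. The same lemma shows that if an edge of $\gamma$ lies in no long relator, then its wall meets $\gamma$ only once. We thus obtain distinct walls separating $x$ from $y$:
\begin{itemize}
\item one for each edge of $\gamma$ lying in no long relator;
\item one for each long $r$ and each good fibre of $r$ crossed by $\gamma_r$ an odd number of times.
\end{itemize}
By Lemma \ref{lem:odd}, it suffices to show that at most $|\gamma_r|/6$ edges of $\gamma_r$ lie in bad fibres.

Write $g=g(r)$ and project $\gamma_r$ to the base graph. Edges in bad fibres project into one of two balls of radius $\lambda g$. Consider a reduced path of length at most $3g/4$ in the base graph. If two of its vertices lie in one of these balls, the subpath between them is a geodesic, since $3g/4+2\lambda g<g$. So the path has at most $2\lambda g$ edges in each ball. As $|\gamma_r|\geqslant g/2$, the projection of $\gamma_r$ can be cut into at most $4|\gamma_r|/g$ such paths. The number of edges in bad fibres is therefore at most $16\lambda|\gamma_r|=|\gamma_r|/6$.
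\end{proof}

\section{Constructing finite presentations}\label{sec:fp}

The class of a-T-menable groups contains the free groups. It is closed under subgroups, finite direct products, countable increasing unions, and extensions with amenable quotient \cite{CCJJV}. We write $[a,b]=aba^{-1}b^{-1}$.

\subsection{Wreath products and ascending extensions}
Let $\Omega=\{1,2,3\}\times\N$, where $0\in\N$, and put $\omega_i=(1,i)$. Let $A$ be Houghton's group of those permutations of $\Omega$ that are eventually translations on each of the three rays. It is amenable and finitely presented \cite{Bro}. It acts $2$-transitively, with point stabilizers isomorphic to $A$. For a group $H$, put
$$\cW(H)=\Big(\bigoplus_\Omega H\Big)\rtimes A .$$
By Cornulier's criterion \cite[Theorem 1.1]{Cor}, $\cW(H)$ is finitely presented whenever $H$ is. We write $h_\omega$ for $h\in H$ placed in coordinate $\omega$, and we identify $h$ with $h_{\omega_0}$.

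Let $\alpha=(\alpha_1,\dots,\alpha_k)$ be endomorphisms of $H$, and put $\alpha_0=\id$. Identify $\Omega\times\{0,\dots,k\}$ with $\Omega$ by $((j,n),i)\mapsto(j,(k+1)n+i)$. The action of $A$ on the first factor then gives an injective endomorphism of $A$. Together with the rule $h_\omega\mapsto\prod_i(\alpha_ih)_{(\omega,i)}$, it defines an injective endomorphism $\Phi_\alpha$ of $\cW(H)$. For $h\in H$,
\begin{equation}\label{eq:Phi}
\Phi_\alpha(h)=h\,(\alpha_1h)_{\omega_1}\cdots(\alpha_kh)_{\omega_k}.
\end{equation}
Form the ascending HNN extension
$$T(H,\alpha)=\langle\, \cW(H),\tau\mid \tau\gamma\tau^{-1}=\Phi_\alpha(\gamma),\ \gamma\in\cW(H)\,\rangle=\Big(\bigcup_{j\geqslant0}\tau^{-j}\cW(H)\tau^j\Big)\rtimes\Z .$$
In the special case $k=1$, $\alpha_1=\id$, we denote it by $\cD(H)$.

These constructions preserve finite presentability and a-T-menability. Both $\cW$ and $\cD$ are functors. Replacing $H$ by $H/N$ replaces $\cW(H)$ and $\cD(H)$ by their quotients by the normal closure of $N$. The same holds for $T(H,\alpha)$ if $N$ is invariant under the $\alpha_i$.

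The doubling in $\cD(H)$ is in the spirit of the mitotic groups of \cite{BDH}. We need it for the following reason.

\begin{lemma}\label{lem:centre}
Every $h\in H$ is a commutator in $\cD(H)$. If $h$ becomes central in a quotient of $\cD(H)$, then it becomes trivial there.
\end{lemma}

\begin{proof}
By \eqref{eq:Phi}, $h_{\omega_1}=[h^{-1},\tau]$, and this element is conjugate to $h$.
\end{proof}

Presentations generated by endomorphisms were studied by Bartholdi \cite{Bar}, who embeds the resulting groups in HNN extensions with one stable letter per endomorphism. The next proposition needs only one stable letter at the last step, and it does not require the endomorphisms to be injective.

\begin{proposition}\label{prop:L}
Let $E$ be finitely presented, let $\alpha_1,\dots,\alpha_k$ be endomorphisms of $E$, and let $\rho\in E$. Let $N$ be the normal closure of the orbit of $\rho$ under the monoid generated by the $\alpha_i$, and put $H=E/N$. Then $T(\cD(H),\cD\alpha)$ is finitely presented, where $\cD\alpha$ denotes the tuple of induced endomorphisms.
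\end{proposition}

\begin{proof}
The group is the quotient of the finitely presented group $T(\cD(E),\cD\alpha)$ by the normal closure of $N$. We show that the single relation $\rho=1$ suffices. Suppose that $w\in E$ is trivial modulo this relation. Conjugating by the stable letter gives
$$(\alpha_1w)_{\omega_1}\cdots(\alpha_kw)_{\omega_k}=1 .$$
Every factor other than the $i$th commutes with the copy of $\cD(E)$ in coordinate $\omega_i$. Hence so does the $i$th. By Lemma \ref{lem:centre}, it is trivial, and so is its conjugate $\alpha_iw$. By induction, the whole orbit of $\rho$ is trivial.
\end{proof}

\subsection{Enumerating relations slowly}
Let $G=F/N$, where $F$ is free on a finite nonempty set $S$ and $N$ is recursively enumerable. Write $S\cup S^{-1}=\{s_1,\dots,s_{b-1}\}$. The \emph{code} of a word $s_{i_1}\cdots s_{i_n}$ is the integer with base $b$ digits $i_1,\dots,i_n$. Matiyasevich's theorem \cite{Mat} says that recursively enumerable sets are Diophantine; it is also used in the proof of Higman's theorem in \cite{LS}. It provides an integer polynomial $f$ such that $n_0\in\N$ is the code of a word representing an element of $N$ if and only if $f(n_0,n_1,\dots,n_l)=0$ for some $n_1,\dots,n_l\in\N$.

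Consider a machine whose state consists of a word $u$, natural numbers $n_0,\dots,n_l,m,e$, and an element $c$ of a fixed finite generating set of $\cD(F)$. Initially $u$ is empty and all the numbers are zero. There are finitely many instructions, and they may be executed in any order:
\begin{itemize}
\item add $1$ to one of $n_1,\dots,n_l,m$;
\item replace $c$ by a specified generator;
\item for a specified $i\in\{1,\dots,b-1\}$: replace $n_0$ by $bn_0+i$, then add $(m-n_0)^2$ to $e$, and append $s_i$ to $u$ if and only if $m=n_0$.
\end{itemize}
The machine has three properties.
\begin{itemize}
\item[(M1)] If $e=0$, then $n_0$ is the code of $u$.
\item[(M2)] Every choice of $u,c,n_1,\dots,n_l$ occurs in some reachable state with $e=0$.
\item[(M3)] After $n\geqslant1$ instructions, $|u|\leqslant1+\log_2n$.
\end{itemize}
For (M2), advance $m$ to the next value of $n_0$ before each letter is written. For (M3), note that $2^{j-1}\leqslant n_0=m\leqslant n$ when the $j$th letter is appended.

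We simulate the machine in the finitely presented group $E_0=\cW(\cD(F))$. Choose $t$ in the outer copy of $A$ with $t^j\omega_0\ne\omega_0$ for all $j\neq0$. For $x,x'\in\cD(F)$ we have
\begin{equation}\label{eq:test}
[t^jxt^{-j},x']=\begin{cases}[x,x']&\text{if }j=0,\\ 1&\text{if }j\neq0.\end{cases}
\end{equation}
Let $Y$ be a finite set of letters. In each state they take the following \emph{values} in $E_0$, with one letter for each item:
\begin{itemize}
\item the elements $u$, $c$ and $t^e$;
\item the elements $t^\mu$, where $\mu$ runs over the monomials in $n_0,\dots,n_l,m$ of degree at most $2+2\deg f$, including the constant monomial;
\item the elements of a fixed finite generating set of $E_0$.
\end{itemize}

For each instruction, every new value is a fixed word in the old values. For the powers of $t$, this holds because the variables $n_0,\dots,n_l,m$ undergo an affine substitution, and $e$ changes by a polynomial of degree at most two in them. For $u$, write $s_i=[x_i,x_i']$ in $\cD(F)$ by Lemma \ref{lem:centre}. By \eqref{eq:test}, the new value is $u[t^jx_it^{-j},x_i']$ with $j=m-bn_0-i$.

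Number the instructions $1,\dots,q$. Instruction $a$ thus gives an endomorphism $\sigma_a$ of the free group $F(Y)$. The initial values give a homomorphism $\varepsilon\colon F(Y)\to E_0$. For $w=a_1\cdots a_n$, put $\sigma_w=\sigma_{a_1}\circ\dots\circ\sigma_{a_n}$. Then $\varepsilon\sigma_w$ gives the values after the run $w$.

Choose $R\in F(Y)$ whose value in every state is $[t^jut^{-j},c]$, where $j=e+f(n_0,\dots,n_l)^2$. By (M1), (M2) and \eqref{eq:test}, the elements $\varepsilon\sigma_w(R)$ are, apart from $1$, exactly the commutators $[u,c]$ with $u\in N$ and $c$ a generator of $\cD(F)$. Lemma \ref{lem:centre} then gives
\begin{equation}\label{eq:Gprime}
E_0/\langle\!\langle\,\varepsilon\sigma_w(R)\ :\ w\,\rangle\!\rangle=\cW(\cD(G))=:G'.
\end{equation}

\subsection{The group $Q$}
Choose an integer $C>q$ with $|\sigma_a(y)|\leqslant C$ for all $a$ and all $y\in Y$. Put $J=6(|R|+5)$. Enlarge $Y$ to $Y'$ by adding letters $z,\theta_1,\dots,\theta_{J+1}$. Let $\varepsilon$ kill the new letters, and set
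$$\sigma_a(z)=z^C,\qquad\sigma_a(\theta_j)=\theta_jz^a\quad(j\leqslant J),\qquad\sigma_a(\theta_{J+1})=\theta_{J+1}.$$
Put $\rho=R\,\theta_1z\,\theta_2z\cdots\theta_Jz\,\theta_{J+1}$. For $w=a_1\cdots a_n$ we get
$$\sigma_w(\rho)=\sigma_w(R)\,\theta_1z^\nu\theta_2z^\nu\cdots\theta_Jz^\nu\theta_{J+1},\qquad\nu=a_1+a_2C+\dots+a_nC^{n-1}+C^n .$$
The number $\nu$ determines $w$, and $|\sigma_w(R)|\leqslant|R|\nu$. A subword $\theta_jz^\nu\theta_{j+1}$ determines both the relator and the position in it. So a piece of $\sigma_w(\rho)$ has length at most $|R|\nu+2\nu+2<J\nu/6$. Thus
$$\Lambda=\langle\, Y'\mid\sigma_w(\rho)\text{ for all }w\,\rangle$$
is a classical $C'(1/6)$ presentation. Finitely generated groups with such presentations, finite or not, are a-T-menable by a theorem of Arzhantseva and Osajda \cite{AO1}.

On $E=E_0\times F(Y')$ define endomorphisms
$$\alpha_a(x,y)=(1,\sigma_ay)\quad(1\leqslant a\leqslant q),\qquad\alpha_{q+1}(x,y)=(\varepsilon y,1).$$
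The orbit of $(1,\rho)$ consists of the elements $(1,\sigma_w(\rho))$, the elements $(\varepsilon\sigma_w(R),1)$, and the identity. By \eqref{eq:Gprime}, the corresponding quotient of $E$ is $H=G'\times\Lambda$. Define
$$\Gamma=\cW(\cD(H)),\qquad Q=T(\cD(H),\cD\alpha).$$
Then $G\leqslant G'\leqslant H\leqslant\Gamma\leqslant Q$. Every $\alpha_i$ with $i\geqslant1$ kills $G'$. By \eqref{eq:Phi}, the endomorphism $\Phi=\Phi_{\cD\alpha}$ of $\Gamma$ therefore fixes $G$ pointwise.

\begin{proposition}\label{prop:Q}
The group $Q$ is finitely presented, and it is a-T-menable if $G$ is. There is a constant $C_1$ such that
$$|g|_G\leqslant C_1|g|_Q\log(2+|g|_Q)\qquad(g\in G).$$
\end{proposition}

\begin{proof}
The first sentence follows from Proposition \ref{prop:L} and the permanence properties above.

By a \emph{length} on a group we mean a nonnegative, symmetric, subadditive function vanishing at $1$. A length on a group $H_0$ extends to $\cW(H_0)$ by taking the maximum over the coordinates and ignoring $A$. This extension is preserved by $\Phi_{\id}$. It therefore extends to $\cD(H_0)$, where we ignore the $\Z$-coordinate.

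Starting from the word length on $G$, we obtain in this way a length on $G'$. Let $\ell_0$ be its pullback to $H$, and put $\ell_{n+1}=\max_{0\leqslant i\leqslant q+1}\ell_n\circ\alpha_i$. Extend each $\ell_n$ to $\Gamma$ as above. Then $\ell_n\leqslant\ell_{n+1}=\ell_n\circ\Phi$.

Generate $\Gamma$ by $Y'$, by generators of $G'$, and by finitely many elements on which all the $\ell_n$ vanish. On the generators of $G'$, the lengths $\ell_n$ do not depend on $n$. For $y\in Y'$, the number $\ell_n(y)$ is at most the largest length in $G'$ of a value $\varepsilon\sigma_w(y)$ with $|w|\leqslant n$. Powers of $t$ have length zero, and all the other values except $u$ lie in a finite set. By (M3), $\ell_n\leqslant C_2\log(2+n)$ on every generator of $\Gamma$, for some constant $C_2$.

Suppose that $g\in G$ is a word of length $n$ in these generators and the stable letter $\tau$ of $Q$. The exponent sum of $\tau$ is zero. Hence $g=\tau^ng\tau^{-n}$ is a product of at most $n$ elements $\Phi^j(\gamma^{\pm1})$, where $0\leqslant j\leqslant2n$ and $\gamma$ is a generator of $\Gamma$. So $|g|_G=\ell_0(g)\leqslant C_2n\log(2+2n)$.
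\end{proof}

\section{Amalgams}\label{sec:amalgams}

For a real Hilbert space $\cH$, let $\cK$ be the Hilbert space generated by unit vectors $\mathbf e(a)$, $a\in\cH$, with $\langle\mathbf e(a),\mathbf e(b)\rangle=\exp(-\|a-b\|^2)$. Isometries of $\cH$ act unitarily on $\cK$, and $\|\mathbf e(a)-\mathbf e(b)\|^2\leqslant2\min\{1,\|a-b\|^2\}$.

\subsection{A-T-menability of doubles}

\begin{definition}
A subgroup $L$ of a countable group $\Gamma$ is \emph{tame} if the following holds. For every finite set $\Sigma\subset\Gamma$ and every $\delta>0$, there are a unitary representation $\pi$ of $\Gamma$, an orthogonal projection $p$ commuting with $\pi(L)$, and a unit vector $\xi=p\xi$, such that
\begin{itemize}
\item $\|\pi(\gamma)\xi-\xi\|<\delta$ for all $\gamma\in\Sigma$;
\item $\|p\pi(\gamma)\eta\|\to0$ for every vector $\eta$, as $L\gamma$ leaves the finite subsets of $L\backslash\Gamma$.
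\end{itemize}
\end{definition}

The representation in the next proof is an instance of Bo\.zejko's operator-valued free products \cite{Boz}.

\begin{proposition}\label{prop:double}
If $\Gamma$ is a-T-menable and $L\leqslant\Gamma$ is tame, then $\Gamma*_L\Gamma$ is a-T-menable.
\end{proposition}

\begin{proof}
The double embeds in $\Gamma*_L(L\times\Z/2)=V\rtimes\Gamma$, where $V$ is the free product of groups $\langle s_x\rangle\cong\Z/2$ indexed by $x\in\Gamma/L$. Take $\pi,p,\xi$ as in the definition, with $\pi$ acting on $\cH_\pi$. Put $p_{\gamma L}=\pi(\gamma)p\pi(\gamma)^*$. Then $p_x\to0$ strongly as $x\to\infty$.

For $1\neq v\in V$, let $x(v)$ be the index of the rightmost letter of $v$. Consider the subspace
$$(\cH_\pi\otimes\delta_1)\oplus\bigoplus_{v\ne1}(1-p_{x(v)})\cH_\pi\otimes\delta_v$$
of $\cH_\pi\otimes\ell^2V$. Let $\Gamma$ act on it diagonally. Let $s_x$ fix $p_x\cH_\pi\otimes\delta_1$ pointwise, and let it act by $\eta\otimes\delta_v\mapsto\eta\otimes\delta_{s_xv}$ on the orthogonal complement. This defines a unitary representation of $V\rtimes\Gamma$. For a reduced word $s_{x_1}\cdots s_{x_m}$, the coefficient of $\xi\otimes\delta_1$ is
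$$\varphi(s_{x_1}\cdots s_{x_m}\gamma)=\langle p_{x_1}\cdots p_{x_m}\pi(\gamma)\xi,\xi\rangle .$$
By a suitable choice of $\Sigma$ and $\delta$, we can make $\varphi$ as close to $1$ as we like on any given finite set.

Consider a sequence of distinct elements with $m$ and $\gamma$ fixed. After passing to a subsequence, some $x_i$ tends to infinity while $x_{i+1},\dots,x_m$ are constant. So $\varphi\to0$ along the sequence.

The function $e^{-\delta m}$ is positive definite on $V\rtimes\Gamma$, since this group acts on the Cayley tree of $V$. Multiply $\varphi$ by it, and by the pullback of a positive definite function on $\Gamma$ that vanishes at infinity. The product is positive definite and vanishes at infinity. It can be made arbitrarily close to $1$ on any finite set.
\end{proof}

\begin{lemma}\label{lem:tame}
In the following statements all groups are countable.
\begin{itemize}
\item[(a)] Preimages and finite intersections of tame subgroups are tame.
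\item[(b)] The equalizer of two homomorphisms into an a-T-menable group is tame.
\item[(c)] If $L$ is tame in each term of an increasing sequence of groups, then it is tame in their union.
\item[(d)] If $L$ is tame in a normal subgroup $\Gamma_0$ of $\Gamma$ and $\Gamma/\Gamma_0$ is amenable, then $L$ is tame in $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Use pullbacks and tensor products of the triples $(\pi,p,\xi)$.

(b) By (a), it suffices to treat the diagonal in $\Gamma\times\Gamma$, where $\Gamma$ acts properly on $\cH$. Let $\Gamma\times\Gamma$ act on $\cK\otimes\cK$, and put $\xi=\mathbf e(0)\otimes\mathbf e(0)$. Rescaling the action on $\cH$ makes $\xi$ almost invariant. Let $p$ be the projection onto the closed span of the vectors $\mathbf e(c)\otimes\mathbf e(c)$. It commutes with the diagonal. The parallelogram law gives
$$p\big(\mathbf e(a)\otimes\mathbf e(b)\big)=e^{-\|a-b\|^2/2}\,\mathbf e\big(\tfrac{a+b}2\big)\otimes\mathbf e\big(\tfrac{a+b}2\big).$$
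The required decay follows, because $\|\gamma_1a-\gamma_2b\|\to\infty$ as $\gamma_2^{-1}\gamma_1\to\infty$.

(c) Choose a term containing $\Sigma$, induce the representation from it, and extend $p$ by zero.

(d) Fix a transversal for $\Gamma/\Gamma_0$, and a finite subset $U$ of it representing a F\o lner set. Each $a^{-1}La$ is tame in $\Gamma_0$. Taking a tensor product over $a\in U$, we obtain a single representation $\pi_0$ of $\Gamma_0$, a vector $\xi_0$, and projections $p_a$ fixing $\xi_0$, where $p_a$ satisfies the definition for $a^{-1}La$. We may take $\xi_0$ almost invariant under any prescribed finite set.

Induce $\pi_0$ to a representation $\pi$ of $\Gamma$. Let $p$ act as $p_a$ on the summand indexed by $a\in U$, and as zero on the other summands. Then $p$ commutes with $\pi(L)$. It fixes $\xi=|U|^{-1/2}\sum_{a\in U}a\otimes\xi_0$, which is almost invariant for suitable $U$ and $\xi_0$. Finally, $p\pi(\gamma)(a'\otimes\eta)$ vanishes unless $\gamma a'\in a\Gamma_0$ for some $a\in U$. In that case its norm is $\|p_a\pi_0(a^{-1}\gamma a')\eta\|$, which tends to zero as $L\gamma\to\infty$.
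\end{proof}

\begin{lemma}\label{lem:GinQ}
If $G$ is a-T-menable, then $G$ is tame in the group $Q$ of Section \ref{sec:fp}.
\end{lemma}

\begin{proof}
Let $L$ be tame in an a-T-menable group $H_0$, and let $U\subset\Omega$ be finite and nonempty. By parts (a) and (b) of Lemma \ref{lem:tame}, the diagonal copy $L_U$ of $L$ on the coordinates in $U$ is tame in $H_0^{U'}$ for every finite $U'\supset U$. By (c) and (d), it is tame in $\cW(H_0)$. Each $\Phi_{\id}^j(L)$ has the form $L_U$. So $L$ is tame in each $\tau^{-j}\cW(H_0)\tau^j$, and hence in $\cD(H_0)$ by (c) and (d).

It follows that $G$, which is tame in itself, is tame in $G'=\cW(\cD(G))$. By (a) and (b), it is tame in $H=G'\times\Lambda$. Hence it is tame in $\cW(\cD(H))$. Since $\Phi$ fixes $G$, a last application of (c) and (d) shows that it is tame in $Q$.
\end{proof}

\subsection{Compression of amalgams}

\begin{definition}
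A metric space has \emph{property} (N) if, for every $\delta>0$ and all sufficiently large $R$, there is a map $f_R$ to a Hilbert space such that
$$\|f_R(x)-f_R(y)\|^2\leqslant R^{\delta-1}d(x,y)$$
for all $x,y$, and $\|f_R(x)-f_R(y)\|\geqslant1$ whenever $d(x,y)\geqslant R$.
\end{definition}

Subsets of $\ell^1$ have (N), since the square root of the $\ell^1$ metric embeds isometrically in a Hilbert space. The property is clearly preserved by finite products and by bi-Lipschitz equivalence.

\begin{lemma}\label{lem:N}
{\rm(a)} A finitely generated group with property {\rm(N)} has Hilbert compression at least $1/2$.

{\rm(b)} Let $d,d'$ be metrics on a set, with $d'\leqslant Cd$ and $d\leqslant Cd'\log(2+d')$ for some constant $C$. If $d$ has {\rm(N)}, then so does $d'$.
\end{lemma}

\begin{proof}
(a) Normalize the maps by $f_R(1)=0$, and put $f=\bigoplus_{j\geqslant j_0}2^{j(1/2-\delta)}f_{2^j}$ with $j_0$ large. Then $\|f(x)-f(y)\|^2\leqslant\sum_j2^{-j\delta}d(x,y)$, so $f$ is Lipschitz. If $j\geqslant j_0$ and $2^j\leqslant d(x,y)<2^{j+1}$, then $\|f(x)-f(y)\|\geqslant2^{j(1/2-\delta)}$. Since $\delta>0$ is arbitrary, the compression is at least $1/2$.

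(b) Use $\mathbf e\circ f_{R/C}$, where $f_{R/C}$ is chosen for $d$ and $\delta/2$. It separates points with $d'\geqslant R$ by at least $1$. For $d'\leqslant R$, the upper bound follows from $d\leqslant C\log(2+R)\,d'$ when $R$ is large. For $d'>R$, it follows from $\|\mathbf e(a)-\mathbf e(b)\|^2\leqslant2$.
\end{proof}

We use Minty's extension theorem \cite{Min}: a map from a subset of any metric space to a Hilbert space satisfying $\|f(x)-f(y)\|^2\leqslant c\,d(x,y)$ extends to the whole space with the same constant $c$. The next proof glues such extensions by a partition of unity, as in \cite{DG}. The partition is modelled on Bartal's decompositions with exponentially distributed radii \cite{Bartal}.

\begin{proposition}\label{prop:amalgam}
Let $P=P_1*_{P_0}P_2$, with $P_1$ and $P_2$ finitely generated. If $P_1$ and $P_2$ have {\rm(N)} for the metrics induced by a word metric on $P$, then $P$ has {\rm(N)}.
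\end{proposition}

\begin{proof}
Generate $P$ by generators of $P_1$ and $P_2$. The vertices of the Bass--Serre tree are cosets of $P_1$ and $P_2$, which we regard as subsets of $P$.

\emph{Step 1: a partition of unity.} For $r\geqslant4$, put $\beta=2(\log r)/r\leqslant1$ and
$$\chi(s)=\min\big\{1,\max\{0,r^{1-2s/r}-1/r\}\big\}.$$
Then $\chi=1$ on $[0,1]$ and $\chi=0$ on $[r,\infty)$. The function $\log(\chi+1/r)$ is $\beta$-Lipschitz, so
\begin{equation}\label{eq:chi}
|\chi(s)-\chi(s')|\leqslant2\beta\,(\chi(s)+1/r)\qquad\text{if }|s-s'|\leqslant1 .
\end{equation}
For $x\in P$, let $v_0,\dots,v_m$ be the geodesic in the tree from $P_1$ to $xP_1$. Put
$$\chi_j(x)=\chi(d(x,v_j)),\qquad S_j(x)=\prod_{i<j}(1-\chi_i(x)),\qquad w_{v_j}(x)=S_j(x)\chi_j(x),$$
and put $w_v(x)=0$ for all other vertices $v$. Thus $w(x)$ is the law of the vertex at which we stop, if we walk along the geodesic and stop at $v_j$ with probability $\chi_j(x)$. It is a probability measure, since $\chi_m(x)=1$. It is supported on cosets within distance $r$ of $x$.

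Let $x,x'\in P$ be adjacent. Every vertex on the tree geodesic from $xP_1$ to $x'P_1$ contains $x$ or $x'$. So the last vertex common to the two walks is within distance $1$ of both points, and both walks stop there at the latest. Couple the walks on their common part, using the same uniform random variable at each vertex. They stop at different vertices with probability at most $\sum_jS_j(x)|\chi_j(x)-\chi_j(x')|$.

A term of this sum vanishes unless $d(x,v_j)\leqslant r+1$. In that case $v_j$ is within distance $2r+3$ of $xP_1$ in the tree, so there are at most $3r$ nonzero terms. By \eqref{eq:chi}, the sum is at most $2\beta(1+3)=8\beta$. Hence, for all $x,y\in P$,
\begin{equation}\label{eq:partition}
\sum_v|w_v(x)-w_v(y)|\leqslant16\beta\, d(x,y).
\end{equation}

\emph{Step 2: gluing.} Fix a small $\delta>0$, let $R$ be large, and take $r=R^{1-2\delta}$. By hypothesis and Minty's theorem, each coset $v$ has a map $f_v\colon P\to\cH$ with two properties. First, $\|f_v(x)-f_v(y)\|^2\leqslant R^{\delta-1}d(x,y)$ for all $x,y\in P$. Second, points of $v$ at distance at least $R/2$ have images at distance at least $1$. Define unit vectors
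$$\xi(x)=\bigoplus_v\sqrt{w_v(x)}\;\mathbf e(f_v(x)).$$
By \eqref{eq:partition}, for large $R$,
$$\|\xi(x)-\xi(y)\|^2\leqslant\big(32\beta+4R^{\delta-1}\big)d(x,y)\leqslant\tfrac14R^{3\delta-1}d(x,y).$$

Suppose that $d(x,y)\geqslant R$ and $w_v(x)w_v(y)>0$. Then $x$ and $y$ lie within $r$ of points of $v$ that are at least $R-2r\geqslant R/2$ apart. Hence
$$\|f_v(x)-f_v(y)\|\geqslant1-2R^{-\delta/2}\geqslant\tfrac12 .$$
It follows that $\langle\xi(x),\xi(y)\rangle\leqslant e^{-1/4}$ whenever $d(x,y)\geqslant R$, and so $\|\xi(x)-\xi(y)\|\geqslant1/2$. The map $2\xi$ satisfies the definition of (N) with $3\delta$ in place of $\delta$.
\end{proof}

\section{Results}\label{sec:results}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
The group $G_0$ of Section \ref{sec:relators} is recursively presented, and Proposition \ref{prop:linear} gives the comparison of metrics. Send $x\in G_0$ to the indicator function of the set of walls separating it from $1$. This is a bi-Lipschitz embedding into $\ell^1$. As for any space with walls, $\sqrt{d_W}$ is the orbit metric of an affine isometric action on a Hilbert space, and this action is proper.

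By (R1), the Cayley graph contains isometric copies of the graphs $\wt\Theta_n$, which we may translate far apart. They are $3$-regular, and their girths tend to infinity. Willett \cite{Wil} proved that a coarse union of such graphs does not have property A. Hence $G_0$ does not have it either.
\end{proof}

\begin{remark}\label{rem:sharp}
For $G_0$, the growth rate $\sqrt d$ of this Hilbert space embedding cannot be improved at all. The argument is that of \cite{LMN}. Let $f$ be a $1$-Lipschitz map to a Hilbert space with $\|f(x)-f(y)\|\geqslant\phi(d(x,y))$, where $\phi\geqslant0$ is nondecreasing. Run the stationary simple random walk $(Z_j)$ on a relator of girth greater than $2k$. The inequality $1-s^k\leqslant k(1-s)$ on $[-1,1]$, applied to the transition operator, gives $\mathbb E\|f(Z_k)-f(Z_0)\|^2\leqslant k$. As in the $3$-regular tree, $\mathbb E\,d(Z_0,Z_k)\geqslant k/3$. So $d(Z_0,Z_k)\geqslant k/6$ with probability at least $1/6$, and $\phi(k/6)^2\leqslant6k$.
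\end{remark}

Now let $G=F/N$ be finitely generated, recursively presented and a-T-menable. Let $Q\geqslant G$ be the group of Section \ref{sec:fp}. Write $Q=\widehat F/\widehat N$, where $\widehat F$ is free on a finite set containing the basis $S$ of $F$, so that $F\cap\widehat N=N$. Bars denote images in $Q$. Put
$$B=\widehat F\times\widehat F,\qquad M=\{(u,v)\in B:\bar u=\bar v\},\qquad K=B*_MB .$$
The subgroup $M$ is Mikhailova's fibre product \cite{Mih}. It is generated by the diagonal and the finitely many pairs $(r,1)$, where $r$ is a defining relator of $Q$. So $K$ is finitely presented.

Let $\kappa\colon K\to B$ be the map that is the identity on both factors. Let $\varphi\colon K\to Q$ send $(u,v)$ to $\bar u$ on the first factor and to $\bar v$ on the second. For $u\in F$, let $u_1,u_2\in K$ be the two copies of $(u,1)$. Let $L$ be the subgroup generated by all of these. Then $\varphi(u_1)=\bar u$ and $\varphi(u_2)=1$, so $\varphi(L)=G$. Put
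$$L^\varphi=\{(l,\varphi(l)):l\in L\},\qquad K^\varphi=\{(k,\varphi(k)):k\in K\}\cong K .$$
Both are subgroups of $K\times Q$. Our group is
$$P=(K\times G)*_{L^\varphi}K^\varphi .$$
It contains $G$. The first proposition about it is a form of Higman's rope trick.

\begin{proposition}\label{prop:Pfp}
The group $P$ is finitely presented.
\end{proposition}

\begin{proof}
Take the free product of $K\times F$ with a second copy $K'$ of $K$. Impose the finitely many relations $(s_1,s)=s_1'$ and $(s_2,1)=s_2'$, for $s\in S$. Then $P$ is obtained by also killing $N\leqslant F$. But if $u\in N$, then $(u,1)\in M$, so $u_1=u_2$ in $K$ and $u_1'=u_2'$ in $K'$. Hence $(u_1,u)=u_1'=u_2'=(u_1,1)$, and $u$ is already trivial.
\end{proof}

\begin{proposition}\label{prop:PaT}
The group $P$ is a-T-menable.
\end{proposition}

\begin{proof}
The subgroup $M$ is the equalizer of two maps $B\to Q$. So $K$ is a-T-menable, by Lemma \ref{lem:tame}(b) and Proposition \ref{prop:double}. The group $P$ embeds in the double of $K\times Q$ along $L^\varphi$. The subgroup $L^\varphi$ is the intersection of $L\times Q$ with the equalizer $K^\varphi$. By the same two results, it suffices to prove that $L$ is tame in $K$.

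By Lemma \ref{lem:GinQ} and Proposition \ref{prop:double}, the group $Q'=Q*_GQ$ is a-T-menable. So is the double $Z$ of $Q'\times Q'$ along its diagonal. The two embeddings $j_0,j_1\colon Q\to Q'$ agree exactly on $G$. They induce homomorphisms $\psi_0,\psi_1\colon K\to Z$, given on each factor by $(u,v)\mapsto(j_i\bar u,j_i\bar v)$. Their equalizer $L_1$ is tame. The subgroup $L_2=\kappa^{-1}(F\times1)$ is also tame, because $F\times1$ is a retract of $B$ and hence an equalizer. We claim that $L=L_1\cap L_2$.

Clearly $L\subset L_1\cap L_2$. Conversely, let $k\in L_1\cap L_2$. Let $K_1\leqslant K$ be generated by the two copies of $\widehat F\times1$. The subgroup $M$ normalizes both copies, and $B=(\widehat F\times1)M$. So $K=K_1M$. The second coordinate of $\kappa(k)$ is trivial, and $M\cap(\widehat F\times1)=\widehat N\times1\subset K_1$. Therefore $k\in K_1$.

Now $K_1=\widehat F*_{\widehat N}\widehat F$ maps onto $Q*Q$ with kernel $\widehat N\times1$. On $K_1$, the map $\psi_i$ is this quotient map followed by $j_i*j_i\colon Q*Q\to Q'*Q'\leqslant Z$. Since $\psi_0(k)=\psi_1(k)$, uniqueness of normal forms shows that the image of $k$ lies in $G*G$. Hence $k=ln$ with $l\in L$ and $n\in\widehat N\times1$. Applying $\kappa$ gives $n\in F\times1$, so $k\in L$.
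\end{proof}

\begin{proposition}\label{prop:PN}
If $G$ has property {\rm(N)}, then so does $P$.
\end{proposition}

\begin{proof}
The two factors of $K$ are retracts, via $\kappa$, and so are undistorted. They are products of free groups, which have (N). By Proposition \ref{prop:amalgam}, $K$ has (N). Hence so does $K\times G$, with its own word metric.

The inclusions of $K\times G$ and $K^\varphi$ define a homomorphism $P\to K\times Q$. Its first coordinate shows that $K^\varphi$ is undistorted in $P$. It also gives a constant $C$ with
$$C^{-1}(|k|_K+|g|_Q)\leqslant|(k,g)|_P\leqslant C(|k|_K+|g|_G)\qquad(k\in K,\ g\in G).$$
By Proposition \ref{prop:Q} and Lemma \ref{lem:N}(b), $K\times G$ has (N) for the metric induced from $P$. Now apply Proposition \ref{prop:amalgam} again.
\end{proof}

Theorem \ref{thm:higman} follows from these three propositions and Lemma \ref{lem:N}(a).

\begin{proof}[Proof of Theorem \ref{thm:main}]
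Apply Theorem \ref{thm:higman} to the group $G_0$ of Theorem \ref{thm:walls}. The resulting group $P$ is finitely presented and a-T-menable, and has Hilbert compression at least $1/2$. It contains $G_0$, so it does not have property A. By the theorem of Guentner and Kaminker \cite[Theorem 3.2]{GK}, its compression is at most $1/2$.
\end{proof}

\section{C*-algebraic context and Questions}\label{sec:questions}

\subsection{Exactness and closed manifolds}
For a finitely generated group, property A is equivalent to exactness of the reduced C*-algebra and to nuclearity of the uniform Roe algebra \cite{Oza}. Both therefore fail for the group $P$ of Theorem \ref{thm:main}. On the other hand, $P$ satisfies the Baum--Connes conjecture with coefficients, by the theorem of Higson and Kasparov \cite{HK}. Being finitely presented, $P$ is the fundamental group of a closed $4$-manifold. The universal cover of this manifold embeds coarsely in a Hilbert space but lacks property A.

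\subsection{Attaining the exponent}
For the infinitely presented group $G_0$, the optimal rate $\sqrt d$ is attained, and by an equivariant map. For $P$ we prove less. We obtain every exponent below $1/2$, by maps that are not equivariant, and we have no good estimate for the growth of a proper cocycle. Is there a finitely presented group without property A that embeds bi-Lipschitz into $\ell^1$? Can such a group act properly on a space with walls?

\subsection{Higher finiteness properties}
We have not shown that $P$ is of type $F_3$, and the usual rope trick is poorly suited to higher finiteness properties \cite{FFZ}. Is there a closed aspherical manifold whose fundamental group is a-T-menable and does not have property A?

\end{document}
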